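\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[thrm]{Definition}

\numberwithin{equation}{section}

\newcommand{\bG}{\mathbf{G}}
\newcommand{\tG}{\widetilde{\mathbf{G}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Simple linear groups with prescribed torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A group is linear if it embeds in a group of matrices over a field.
We prove that every linear group embeds in a simple linear group which has, up to conjugacy, no new finite subgroups.
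We also prove that every connected simple Lie group with trivial centre has a dense subgroup which is simple and torsion-free.
In particular there are infinite simple linear groups without involutions, in every characteristic and inside $\SO(3)$.
\end{abstract}

\maketitle

\section{Introduction}

\emph{Throughout, $\Omega$ is an uncountable algebraically closed field of any characteristic.}

\medskip

The familiar non-abelian simple linear groups contain involutions.
For finite groups this is the Feit--Thompson theorem.
Infinite periodic simple linear groups are groups of Lie type over locally finite fields, by work of Belyaev, Borovik, Hartley--Shute and Thomas (see \cite{Thomas}).
Finitely generated linear groups are residually finite by a theorem of Malcev, so they provide no further simple groups.

Model theory gives a reason to ask whether involutions are unavoidable.
Poizat \cite{Poizat} studied the simple groups of matrices that are definable in a field of finite Morley rank with extra structure.
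He showed that a non-algebraic one could only occur in characteristic zero, and that it would consist of semisimple elements.
Borovik and Burdges \cite{BB} added that it would have no involutions.
This work leads to a question, associated with Poizat, in which no model theory is left:
\emph{is there an infinite simple linear group without involutions, for instance a subgroup of $\SO(3)$?}
A stronger form asks for a non-trivial simple linear group with no torsion at all.
We know of no earlier example of either kind.

We answer both questions affirmatively, and we show that simplicity puts no restriction on the torsion of a linear group.
Any subgroup $\Gamma$ of $\GL_n(F)$ has an embedding
\begin{displaymath}
\Gamma\leq\Delta\leq\PGL_{n+1}(\Omega),
\end{displaymath}
for a suitable extension $\Omega$ of $F$, such that $\Delta$ is simple and every finite subgroup of $\Delta$ is conjugate in $\Delta$ to a subgroup of $\Gamma$ (Theorem \ref{thm:linear}).
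If $\Gamma$ is a countable subgroup of $\SO(3)$, $\PU(n)$ or $\PSL_n(\mathbb R)$, then $\Delta$ can be found inside the same Lie group (Theorem \ref{thm:main}).
Dense torsion-free simple subgroups exist in all the adjoint simple Lie groups and in all the adjoint simple algebraic groups over $\Omega$ (Theorem \ref{thm:torsionfree}).
The construction uses fields of infinite transcendence degree. We make no claim about groups of finite Morley rank or about matrices with algebraic entries.

As in the embedding theorems of Higman, Neumann and Neumann \cite{HNN}, we deal with one pair of elements $g\neq1$ and $h$ at a time, and we enlarge the group until $h$ lies in the normal closure of $g$.
Two matrices can only be made conjugate when their eigenvalues agree, and imposing this equality might create unwanted relations.
To avoid this we work with two groups, each of which is generic when considered alone.
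The first is a free product of $\Gamma$ with a free group. It contains elements $u_1,u_2,u_3$ that are congruent to $1,1,h$ modulo the normal closure of $g$.
The second is a free group on $y_1,y_2$, the fundamental group of a pair of pants.
The conjugacy classes of $y_1$, $y_2$ and $y_1y_2$ vary independently, so they can be matched with those of $u_1,u_2,u_3$.
We glue the groups along these three pairs of elements and prove that a generic gluing is faithful.

The tools that prove faithfulness are classical.
Transcendental parameters were used to represent free products by Nisnewitsch \cite{Nis}, and amalgams by Wehrfritz \cite{Weh} and Shalen \cite{Shalen}.
The freeness of a generic element over a group of constants was studied by Golubchik and Mikhalev \cite{GM} and by Tomanov \cite{Tom}.
Dominant eigenvalues over valued fields come from Tits \cite{Tits}.
Twisting along centralizers goes back to Baumslag \cite{Bau}, and it was used in \cite{BGSS} to embed surface groups densely in Lie groups.
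The closest construction that we know is due to Glasner and Gulko \cite{GG}, who iterated free products and HNN extensions inside a fixed linear group to obtain sharply $2$-transitive groups.

Section \ref{sec:generic} fixes the notation and gives a criterion for an element to have infinite order.
Section \ref{sec:frames} proves that certain eigenlines in the two groups above are in general position.
The groups are glued in Section \ref{sec:gluing}, and Section \ref{sec:simple} contains the embedding theorem and its consequences.

\section{Generic points and leading terms}\label{sec:generic}

Let $\bG$ be a simple algebraic group of adjoint type, split over the prime field, which we identify with its group of $\Omega$-points.
We fix a split maximal torus $T$ and opposite Borel subgroups $TU$ and $TU^-$.
Our references are \cite{Borel} for algebraic groups and \cite{Serre} for groups acting on trees.

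We treat two cases together.
\begin{itemize}
\item In the \emph{algebraic case}, $G:=\bG$ and $\kappa$ is an infinite cardinal less than $|\Omega|$.
\item In the \emph{real case}, $\Omega=\mathbb C$, $G$ is the identity component of a real form of $\bG$, and $\kappa=\aleph_0$.
\end{itemize}
In both cases $G$ is Zariski dense in $\bG$ and simple as an abstract group.
A set is \emph{small} if its cardinality is at most $\kappa$.
The letter $k$ always denotes a small algebraically closed subfield of $\Omega$.
Any small subset of $\bG$ lies in some $\bG(k)$.

\subsection{Generic points}
A point of an irreducible $k$-variety $X$ is \emph{generic over $k$} if it lies in no proper closed $k$-subvariety.
If a $k$-open subset of $X$ has a point over some extension of $k$, then it contains all the generic points.
Thus an open condition holds at generic points as soon as we check it at one point, over any field.

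Since $\Omega$ has infinite transcendence degree over $k$, generic points exist in $X(\Omega)$.
In the real case, let $H$ be a connected Lie subgroup which is Zariski dense in a connected algebraic $k$-group $X$.
A proper subvariety of $X$ meets $H$ in a null set and $k$ is countable, so almost every point of $H$ is generic.
This applies to $G^r\subseteq\bG^r$.
It also applies to the identity component of the group of real points of a torus defined over $\mathbb R$.

\subsection{Extreme weights}
Let $\tG$ be the simply connected cover of $\bG$.
We fix an irreducible $\tG$-module $V$ and a subset $\cO\subseteq\bG$ in one of the following ways:
\begin{itemize}
\item[(a)] $\bG=\PGL_n$, $V$ is the natural module and $\cO:=\bG\setminus\{1\}$;
\item[(b)] $\bG$ is arbitrary, the highest weight of $V$ is the sum of the fundamental weights, and $\cO$ is the set of regular semisimple elements.
\end{itemize}
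The set $\cO$ is Zariski open and invariant under conjugation.

\begin{definition}
A subgroup of $\bG$ is \emph{admissible} if it is small and all its non-trivial elements belong to $\cO$.
\end{definition}

Under (a) every small subgroup is admissible.
We let elements of $\bG$ act on $V$ through lifts to $\tG$.
These operators are defined up to roots of unity, which will not affect our statements.

Let $P^+$ and $P^-$ be the projections of $V$ onto its highest and lowest weight lines along the other weight spaces. For $x\in\bG$ put
\begin{displaymath}
P^{\pm}_x:=xP^{\pm}x^{-1}.
\end{displaymath}
These operators have rank one and only depend on $xT$.
They are interchanged when $x$ is multiplied on the right by a representative of the longest element of the Weyl group.
We will repeatedly use that, for operators $Q_0,\dots,Q_m$ of rank one,
\begin{equation}\label{eq:rankone}
Q_0c_1Q_1\cdots c_mQ_m\neq0\quad\Longleftrightarrow\quad Q_{i-1}c_iQ_i\neq0\ \text{ for all } i.
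\end{equation}
Recall also that if $t\in T$ is regular, then its $U^-$-conjugates fill the coset $U^-t$, and its $U$-conjugates fill $tU$.

\begin{lem}\label{lem:coefficients}
Let $c\in\bG(k)$, let $(x,x')\in\bG^2$ be generic over $k$ and let $\eps,\delta$ be signs. Then
\begin{enumerate}
\item $P^\eps_xcP^\delta_{x'}\neq0$,
\item $P^\eps_xcP^\eps_x\neq0$, and
\item $P^{-\eps}_xcP^\eps_x\neq0$ provided that $c\in\cO$.
\end{enumerate}
\end{lem}
\begin{proof}
The conditions are open, so it suffices to satisfy each of them at one point.
Using the longest element of the Weyl group we may assume that $\eps=\delta=+$.
For (1) take $x=cx'$.
For (2) take $x$ with $x^{-1}cx\in TU$.

Consider (3) under (a).
Since $c$ is not scalar, there are a vector $v$ and a linear form $f$ with $f(v)=0$ and $f(cv)\neq0$.
Choose $x$ so that $v$ spans the image of $P^+_x$ and $\ker f=\ker P^-_x$.

Under (b) we may assume that $c\in T$.
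The $U^-$-orbit of a highest weight vector spans $V$, so $P^-nP^+\neq0$ for some $n\in U^-$.
Choose $x\in U^-$ with $x^{-1}cx=nc$.
Then $P^-x^{-1}cxP^+$ is a non-zero multiple of $P^-nP^+$.
\end{proof}

\subsection{Leading terms}
Given an algebraically closed field $k_1\supseteq k$, we endow $L:=k_1((\tau))$ and its algebraic closure $\bar L$ with the $\tau$-adic absolute value, so $|\tau|<1$.
The norm of an operator is the largest absolute value of its entries in a fixed basis of weight vectors of $V$.
We write $O(\tau)$ for a matrix with entries in $\tau k_1[[\tau]]$.

Let $\chi$ be the highest weight of $V$ and $\lambda$ the sum of the positive coroots.
Put $d:=\langle\chi,\lambda\rangle>0$ and $\theta:=\lambda(\tau^{-1})\in\tG(L)$.
The lowest weight pairs with $\lambda$ to $-d$, and the remaining weights give values strictly between $-d$ and $d$. Hence
\begin{equation}\label{eq:theta}
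\tau^d\theta^{\pm1}=P^{\pm}+O(\tau).
\end{equation}

\begin{lem}\label{lem:proximal}
Let $w\in\tG(L)$ satisfy $\tau^ew=M+O(\tau)$, where $e$ is an integer and $M$ is a matrix over $k_1$ of rank one with $M^2\neq0$.
Then $w$ has a simple eigenvalue of absolute value $|\tau|^{-e}$, and its other eigenvalues have smaller absolute value.
The image of $w$ in $\bG(L)$ has infinite order and belongs to $\cO$.
\end{lem}
\begin{proof}
Modulo $\tau$, the characteristic polynomial of $\tau^ew$ is $X^{\dim V-1}(X-\tr M)$, and $\tr M\neq0$.
This proves the first assertion.
In particular no positive power of $w$ is scalar, which completes the proof under (a).

Under (b), conjugate the semisimple part of $w$ over $\bar L$ to an element $t$ of the maximal torus with $|\alpha(t)|\geq1$ for all positive roots $\alpha$.
Then $\chi(t)$ is the dominant eigenvalue.
For each simple root $\alpha$, the reflection $\chi-\alpha$ of $\chi$ is another weight of $V$, so $|\alpha(t)|>1$.
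Thus $t$ is regular.
The unipotent part of $w$ lies in the connected centralizer of its semisimple part, which is a torus, so it is trivial.
\end{proof}

\section{Frames for generic subgroups}\label{sec:frames}

The purpose of this section is to obtain the general position needed to glue two subgroups of $\bG$ along cyclic subgroups.

\begin{definition}
A \emph{frame} of a semisimple element $u\in\bG$ is an element $x\in\bG$ with $x^{-1}ux\in T$.
Let $u_1,u_2,u_3$ be semisimple elements of a subgroup $A$.
Frames $x_1,x_2,x_3$ of these elements are \emph{transverse in $A$} if
\begin{equation}\label{eq:transverse}
P^\eps_{x_i}\,c\,P^\delta_{x_j}\neq0
\end{equation}
for all signs $\eps,\delta$, all $i,j$ and all $c\in A$, except possibly when $i=j$ and $c\in\langle u_i\rangle$.
\end{definition}

\subsection{Frames for free products}
Let $\Gamma\leq\bG(k)$ be admissible, and let $F_r$ be the free group on $a_1,\dots,a_r$.
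We use the same letters for the coordinates of a point $a\in\bG^r$.
A \emph{standard triple} in $\Gamma*F_r$ consists of three elements
\begin{equation}\label{eq:standard}
u_j=h_j\prod_{i\in I_j}a_ig_ia_i^{-1}\qquad(j=1,2,3),
\end{equation}
where $h_j\in\Gamma$, $g_i\in\Gamma\setminus\{1\}$, and $I_1,I_2,I_3$ are disjoint subsets of $\{1,\dots,r\}$ with at least three elements each.
The factors are taken in increasing order of $i$.

\begin{prop}\label{prop:free}
Let $a\in\bG^r$ be generic over $k$ and let $A:=\langle\Gamma,a_1,\dots,a_r\rangle$.
\begin{enumerate}
\item The natural map $\Gamma*F_r\to A$ is an isomorphism and $A$ is admissible.
\item If the elements of a standard triple are semisimple in $A$, then they have frames which are transverse in $A$.
\end{enumerate}
\end{prop}
\begin{proof}
We first construct a convenient generic point over a valued field.
Choose $k_1$ so that $\bG(k_1)^r$ contains a point $(z_1,\dots,z_r)$ generic over $k$.
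The big cell of $\tG$ is an open subset of an affine space, and $\tau k_1[[\tau]]$ contains infinitely many algebraically independent elements over $k_1(\tau)$.
Hence there is a point $(n_1,\dots,n_r)\in\tG(k_1[[\tau]])^r$, congruent to the identity modulo $\tau$, whose coordinates in the big cell are algebraically independent over $k_1(\tau)$.
Put $a_i':=z_i\theta z_i^{-1}n_i$.
The resulting point $a'\in\bG(L)^r$ is generic over $k$, and by \eqref{eq:theta}
\begin{equation}\label{eq:letters}
\tau^d(a_i')^{\pm1}=P^\pm_{z_i}+O(\tau).
\end{equation}
Let $E$ be the algebraic closure of $k(a')$ in $\bar L$.
There is a $k$-embedding $E\to\Omega$ that sends $a'$ to $a$.
Therefore it is enough to prove the statement for $a'$, with frames in $\bG(E)$.

(1) Write $w\in\Gamma*F_r$ in reduced form $c_0b_1c_1\cdots b_\ell c_\ell$.
Here $c_\nu\in\Gamma$, each $b_\nu$ is a letter $a_i^{\pm1}$, and $c_\nu\neq1$ whenever $b_{\nu+1}=b_\nu^{-1}$.
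Put $\ell(w):=\ell$.
If $\ell>0$, then \eqref{eq:letters} gives
\begin{displaymath}
\tau^{d\ell}w(a')=c_0Q_1c_1\cdots Q_\ell c_\ell+O(\tau),
\end{displaymath}
where $Q_\nu=P^\pm_{z_i}$ if $b_\nu=a_i^{\pm1}$.
Lemma \ref{lem:coefficients} and the admissibility of $\Gamma$ show that $Q_\nu c_\nu Q_{\nu+1}\neq0$ for $1\leq\nu<\ell$.
By \eqref{eq:rankone} the leading term has rank one. In particular,
\begin{equation}\label{eq:norm}
\|w(a')\|=|\tau|^{-d\ell(w)},
\end{equation}
and this also holds when $\ell(w)=0$.

An element which is not conjugate into $\Gamma$ is conjugate to some $w$ with $\ell(w^2)=2\ell(w)>0$.
By \eqref{eq:norm} the leading term of $w(a')$ has non-zero square.
Lemma \ref{lem:proximal} shows that $w(a')$ has infinite order and belongs to $\cO$.
This proves (1).

(2) Let $\mathcal T$ be the Bass--Serre tree of $\Gamma*F_r$ for the graph with one vertex group $\Gamma$ and $r$ loops with trivial edge groups.
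Its oriented edges are labelled by the letters $a_i^{\pm1}$, and the action preserves labels and is free on edges.
For the base vertex $o$ we have $\ell(w)=\operatorname{dist}(o,wo)$.

Let $I_j=\{i_1<\dots<i_m\}$.
The element $u_j$ translates by $\ell(u_j)=2m$ along an axis $\Lambda_j$ through $o$.
One period of $\Lambda_j$, read forwards and backwards, has the labels
\begin{displaymath}
a_{i_1},a_{i_1}^{-1},\dots,a_{i_m},a_{i_m}^{-1}
\qquad\text{and}\qquad
a_{i_m},a_{i_m}^{-1},\dots,a_{i_1},a_{i_1}^{-1}.
\end{displaymath}
Suppose that $c$ maps a ray of $\Lambda_j$ onto a ray of $\Lambda_i$.
The labels force $i=j$.
Since $m\geq3$, they also force the two rays to point in the same direction.
Each label occurs once in a period, so $c$ agrees with a power of $u_i$ on an edge. Hence $c\in\langle u_i\rangle$.

Now assume that $i\neq j$ or $c\notin\langle u_i\rangle$.
Then $\Lambda_i$ and $c\Lambda_j$ have no common ray, so there is a constant $C$ such that
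\begin{equation}\label{eq:cancel}
\ell(u_i^{\eps N}cu_j^{\delta N})=\operatorname{dist}(u_i^{-\eps N}o,\,cu_j^{\delta N}o)\geq N\ell(u_i)+N\ell(u_j)-C
\end{equation}
for all $N\geq0$ and all signs.

From now on we evaluate all the words at $a'$.
Since $u_j$ is semisimple, it has a frame $x_j\in\bG(E)$.
After adjusting by the Weyl group we may assume that $|\alpha(x_j^{-1}u_jx_j)|\geq1$ for all positive roots $\alpha$.
The eigenvalue $\mu_{j,\delta}$ of $u_j^\delta$ on the image of $P^\delta_{x_j}$ then has maximal absolute value.
Lemma \ref{lem:proximal}, applied to $u_j^\delta$, gives
\begin{displaymath}
|\mu_{j,\delta}|=|\tau|^{-d\ell(u_j)}
\qquad\text{and}\qquad
\lim_{N\to\infty}\mu_{j,\delta}^{-N}u_j^{\delta N}=P^\delta_{x_j}.
\end{displaymath}
Together with \eqref{eq:norm} and \eqref{eq:cancel}, this implies that
\begin{displaymath}
\|P^\eps_{x_i}cP^\delta_{x_j}\|
=\lim_{N\to\infty}|\tau|^{dN(\ell(u_i)+\ell(u_j))}\,\|u_i^{\eps N}cu_j^{\delta N}\|
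\geq|\tau|^{dC}>0.\qedhere
\end{displaymath}
\end{proof}

\subsection{Frames for a pair of pants}
Proposition \ref{prop:free} provides one transverse choice of frames.
For the second group we need every choice to be transverse.

\begin{prop}\label{prop:pants}
Let $(y_1,y_2)\in\bG^2$ be generic over $k$, and put $y_3:=y_1y_2$ and $B:=\langle y_1,y_2\rangle$.
Then $B$ is admissible and free on $y_1,y_2$.
The elements $y_1,y_2,y_3$ are regular semisimple, and any frames $x_1,x_2,x_3$ of them are transverse in $B$.
\end{prop}
\begin{proof}
The first assertion is Proposition \ref{prop:free} with $\Gamma=1$.
Any two of $y_1,y_2,y_3$ form a basis of $B$.
They also form a generic point of $\bG^2$, since the change of basis is an automorphism of this variety.
In particular each $y_j$ is regular semisimple.

Fix $i,j,c$ with $i\neq j$ or $c\notin\langle y_i\rangle$.
Choose $p\neq q$ with $i,j\in\{p,q\}$, and write $c$ as a reduced word in $y_p,y_q$.
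Powers of $y_i$ at the beginning of $c$ and powers of $y_j$ at its end only multiply the left-hand side of \eqref{eq:transverse} by non-zero scalars, so we remove them.
If the remaining word is empty, then $i\neq j$.

The irreducible variety $Y:=(\bG/T\times T)^2$ has the same dimension as $\bG^2$, and it maps to $\bG^2$ by $(xT,t)\mapsto xtx^{-1}$ on each factor.
Our frames define a point of $Y$ above $(y_p,y_q)$.
Counting transcendence degrees shows that this point is generic.
Since \eqref{eq:transverse} is an open condition on $Y$, we may check it at the point $(z_pT,\theta,z_qT,\theta)$, where $(z_p,z_q)\in\bG(k_1)^2$ is generic over $k$.

At this point, \eqref{eq:theta} shows that the left-hand side of \eqref{eq:transverse}, multiplied by a suitable power of $\tau$, reduces modulo $\tau$ to a product of operators $P^\pm_{z_p}$ and $P^\pm_{z_q}$.
Two consecutive factors are either equal or have different subscripts.
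By Lemma \ref{lem:coefficients}(1) and \eqref{eq:rankone} the product is not zero.
\end{proof}

\section{Gluing a pair of pants}\label{sec:gluing}

In this section we enlarge an admissible subgroup of $G$ so that one given element falls into the normal closure of another.

\subsection{Matching conjugacy classes}
We need the Gauss decomposition with prescribed semisimple part, in the following form.

\begin{thrm}[Ellers--Gordeev, see \cite{CEG}]\label{thm: EG}
For every $t\in T$, every non-trivial element of $\bG$ is conjugate to an element of $U^-tU$.
\end{thrm}

\begin{lem}\label{lem:dominant}
The following morphisms are dominant:
\begin{enumerate}
\item $\Psi\colon\bG^5\to\bG^3$, $(y_1,y_2,s_1,s_2,s_3)\mapsto(s_1y_1s_1^{-1},\,s_2y_2s_2^{-1},\,s_3y_1y_2s_3^{-1})$;
\item $\bG^m\to\bG$, $a\mapsto\prod_ia_iga_i^{-1}$, where $g\neq1$ and $m=\dim\bG$.
\end{enumerate}
\end{lem}
\begin{proof}
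(1) Let $t_1,t_2\in T$ be regular.
Every element of $U^-t_1t_2U=(U^-t_1)(t_2U)$ is the product of a conjugate of $t_1$ and a conjugate of $t_2$.
By Theorem \ref{thm: EG}, the image of $\Psi$ contains all the triples whose first two entries are regular semisimple and whose third entry is not $1$.

(2) Let $C$ be the conjugacy class of $g$, and let $X_\nu$ be the closure of the product of $\nu$ copies of $C$.
These sets are irreducible and $\dim X_1\geq1$.
If $\dim X_{\nu+1}=\dim X_\nu$, then $cX_\nu=X_{\nu+1}$ for all $c\in C$.
In that case $X_\nu$ is invariant under left multiplication by the non-trivial normal subgroup $\langle C^{-1}C\rangle$, so $X_\nu=\bG$.
Hence $X_m=\bG$.
\end{proof}

\begin{prop}\label{prop:matching}
Let $\Gamma\leq G\cap\bG(k)$ be admissible and let $g,h\in\Gamma$ with $g\neq1$.
There is a standard triple \eqref{eq:standard} with $h_1=h_2=1$, $h_3=h$ and all $g_i\in\{g,g^{-1}\}$, and there are
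\begin{enumerate}
\item a point $a\in G^r$ generic over $k$,
\item a point $(y_1,y_2)\in G^2$ generic over $k$, and
\item elements $s_1,s_2,s_3\in G$,
\end{enumerate}
such that $u_j(a)=s_jy_js_j^{-1}$ for $j=1,2,3$, where $y_3=y_1y_2$.
In the algebraic case we can take $|I_j|=\dim\bG$ for all $j$.
\end{prop}
Note that the points in (1) and (2) are not required to be independent.
\begin{proof}
Given a standard triple, let $\Phi\colon\bG^r\to\bG^3$ be the $k$-morphism $a\mapsto(u_1(a),u_2(a),u_3(a))$.
It is enough to find generic points $a\in G^r$ and $p\in G^5$ with $\Phi(a)=\Psi(p)$.

In the algebraic case take $|I_j|=\dim\bG\geq3$ and $g_i=g$ for all $i$.
By Lemma \ref{lem:dominant}, both $\Phi$ and $\Psi$ are dominant.
For any generic $a$ and $p$, the points $\Phi(a)$ and $\Psi(p)$ are therefore generic in $\bG^3$.
The resulting $k$-isomorphism $k(\Psi(p))\to k(\Phi(a))$ extends to an automorphism of $\Omega$, because $\Omega$ has transcendence degree $|\Omega|$ over both fields.
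Replace $p$ by its image under this automorphism.

In the real case, a dominant morphism is a submersion on a non-empty Zariski open set.
Thus the restrictions to powers of $G$ of the maps in Lemma \ref{lem:dominant} are submersions at some points.
Fix such a point $p_0\in G^5$ for $\Psi$.
Let $w_0$ be the value of the second map at such a point.

Since $G$ is simple, for every $w\in G$ the element $w_0^{-1}w$ is a product of $G$-conjugates of $g^{\pm1}$.
Appending these factors, we obtain a map $a\mapsto\prod_ia_ig^{\pm1}a_i^{-1}$ which is a submersion at a point where its value is $w$.
We do this once for each $j$, with disjoint sets of variables.
This gives a standard triple of the required form and a point $a_0\in G^r$ such that $\Phi(a_0)=\Psi(p_0)$ and $\Phi$ is a submersion at $a_0$.

The non-generic points of $G^r$ and $G^5$ form null sets.
By the local form of submersions and Fubini's theorem, almost every point of $G^3$ near $\Psi(p_0)$ has a generic preimage under $\Phi$ and a generic preimage under $\Psi$.
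\end{proof}

\subsection{Twisting}
Let $A,B\leq G$ be admissible.
Suppose that for $j=1,2,3$ we are given regular semisimple elements $u_j\in A$ and $y_j\in B$, and elements $s_j\in G$ with $u_j=s_jy_js_j^{-1}$.
Consider the graph of groups with vertex groups $A$ and $B$ and three edges, the $j$th of which identifies $u_j$ with $y_j$.
Its fundamental group is
\begin{equation}\label{eq:Pi}
\Pi:=\langle A,B,e_1,e_2,e_3\mid e_1=1,\ e_jy_je_j^{-1}=u_j\ \ (j=1,2,3)\rangle,
\end{equation}
where $A$ and $B$ are regarded as disjoint abstract groups.

\begin{prop}\label{prop:twist}
Assume that the $y_j$ have frames $x_j$ which are transverse in $B$, and that the frames $s_jx_j$ of the $u_j$ are transverse in $A$.
Then the inclusion of $A$ in $G$ extends to an embedding of $\Pi$ onto an admissible subgroup of $G$.
\end{prop}
\begin{proof}
Choose $k$ so that $\bG(k)$ contains $A$, $B$ and all the $s_j$ and $x_j$.
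Let $S_j:=x_jTx_j^{-1}$, the connected centralizer of $y_j$.
For $z\in S:=S_1\times S_2\times S_3$ put $t_j:=s_jz_j$.
Then $t_jy_jt_j^{-1}=u_j$, so
\begin{displaymath}
c\mapsto c\quad(c\in A),\qquad b\mapsto t_1bt_1^{-1}\quad(b\in B),\qquad e_j\mapsto t_jt_1^{-1}
\end{displaymath}
defines a homomorphism $\rho_z\colon\Pi\to\bG$.
In the real case the tori $S_j$ are defined over $\mathbb R$, since $y_j\in G$.
Hence in both cases we can choose $z\in S\cap G^3$ generic over $k$, and then $\rho_z(\Pi)\leq G$.

It remains to show that $\rho_z(w)\in\cO$ for every $w\neq1$.
This is clear if $w$ is conjugate into $A$ or $B$.
Otherwise, after conjugating, $w$ has a cyclically reduced form
\begin{displaymath}
w=\prod_{\nu=1}^{m}c_\nu\,e_{i_\nu}b_\nu e_{j_\nu}^{-1},\qquad m\geq1,\quad c_\nu\in A,\quad b_\nu\in B.
\end{displaymath}
This means that, with subscripts modulo $m$, we have $b_\nu\notin\langle y_{i_\nu}\rangle$ whenever $i_\nu=j_\nu$, and $c_{\nu+1}\notin\langle u_{j_\nu}\rangle$ whenever $j_\nu=i_{\nu+1}$.
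The image of $w$ is $\prod_\nu c_\nu t_{i_\nu}b_\nu t_{j_\nu}^{-1}$.

The condition $\rho_z(w)\in\cO$ is $k$-open in $z$, so we may check it at the point $z_j=x_j\theta x_j^{-1}$ over $k((\tau))$.
There \eqref{eq:theta} gives $\tau^dt_j^{\pm1}=Q_j^\pm+O(\tau)$, where
\begin{displaymath}
Q_j^+:=s_jP^+_{x_j}=P^+_{s_jx_j}s_j
\qquad\text{and}\qquad
Q_j^-:=P^-_{x_j}s_j^{-1}=s_j^{-1}P^-_{s_jx_j}.
\end{displaymath}
Thus $\tau^{2md}\rho_z(w)=M+O(\tau)$ with $M:=\prod_\nu c_\nu Q^+_{i_\nu}b_\nu Q^-_{j_\nu}$.
Transversality in $B$ and in $A$ gives, respectively,
\begin{displaymath}
Q^+_{i_\nu}b_\nu Q^-_{j_\nu}\neq0
\qquad\text{and}\qquad
Q^-_{j_\nu}c_{\nu+1}Q^+_{i_{\nu+1}}\neq0
\end{displaymath}
for all $\nu$ modulo $m$.
By \eqref{eq:rankone}, $M$ has rank one and $M^2\neq0$.
Lemma \ref{lem:proximal} now shows that $\rho_z(w)\in\cO$.
\end{proof}

\subsection{Enlarging a normal closure}
We say that an inclusion $\Gamma\leq\Gamma'$ \emph{adds no torsion} if every finite subgroup of $\Gamma'$ is conjugate in $\Gamma'$ to a subgroup of $\Gamma$.
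This property is transitive, and it is preserved by unions of chains of overgroups of $\Gamma$.

\begin{prop}\label{prop:step}
Let $\Gamma\leq G$ be admissible and let $g,h\in\Gamma$ with $g\neq1$.
There is an admissible group $\Gamma'$ with $\Gamma\leq\Gamma'\leq G$ such that $\Gamma\leq\Gamma'$ adds no torsion and $h$ is a product of $\Gamma'$-conjugates of $g^{\pm1}$.
In the algebraic case $3\dim\bG$ factors suffice.
\end{prop}
\begin{proof}
Choose $k$ with $\Gamma\leq\bG(k)$, and take $a,u_j,y_j,s_j$ as in Proposition \ref{prop:matching}.
By Propositions \ref{prop:free} and \ref{prop:pants}, the groups
\begin{displaymath}
A:=\langle\Gamma,a_1,\dots,a_r\rangle\cong\Gamma*F_r
\qquad\text{and}\qquad
B:=\langle y_1,y_2\rangle\cong F_2
\end{displaymath}
are admissible.
Each $u_j$ is conjugate to $y_j$, so it is regular semisimple.
Proposition \ref{prop:free} provides frames $x_j'$ of the $u_j$ which are transverse in $A$.
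The elements $x_j:=s_j^{-1}x_j'$ are frames of the $y_j$, and by Proposition \ref{prop:pants} they are transverse in $B$.
Let $\Gamma'$ be the copy of $\Pi$ given by Proposition \ref{prop:twist}.

A finite group acting on a tree without inversions fixes a vertex.
Hence a finite subgroup of $\Pi$ is conjugate into $A$ or into the torsion-free group $B$, and a finite subgroup of $A$ is conjugate into $\Gamma$.
So $\Gamma\leq\Gamma'$ adds no torsion.

In $\Pi$ the equality $y_3=y_1y_2$ reads
\begin{equation}\label{eq:relation}
e_3^{-1}u_3e_3=u_1\,e_2^{-1}u_2e_2.
\end{equation}
The elements $u_1$, $u_2$ and $h^{-1}u_3$ are products of $|I_1|$, $|I_2|$ and $|I_3|$ conjugates of $g^{\pm1}$.
Therefore $h=u_3(h^{-1}u_3)^{-1}$ is a product of $|I_1|+|I_2|+|I_3|$ such conjugates.
\end{proof}

\section{Simple linear groups revisited}\label{sec:simple}

\subsection{The embedding theorem}
We now iterate Proposition \ref{prop:step}.

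\begin{thrm}\label{thm:main}
Let $\Gamma$ be a subgroup of $G$, with $|\Gamma|<|\Omega|$ in the algebraic case and with $\Gamma$ countable in the real case.
Assume that $\bG=\PGL_n$, or that all the non-trivial elements of $\Gamma$ are regular semisimple.
Then there is a group $\Delta$ with $\Gamma\leq\Delta\leq G$ and $|\Delta|=\max(|\Gamma|,\aleph_0)$ such that
\begin{enumerate}
\item $\Delta$ is simple;
\item every finite subgroup of $\Delta$ is conjugate in $\Delta$ to a subgroup of $\Gamma$;
\item $\Delta$ is Zariski dense in $\bG$, and it is dense in the Lie group $G$ if $\Omega=\mathbb C$ and $\Gamma$ is countable;
\item in the algebraic case, for every $g\neq1$ in $\Delta$, every element of $\Delta$ is a product of $3\dim\bG$ conjugates of $g^{\pm1}$ in $\Delta$.
\end{enumerate}
Under the second assumption, $\Delta$ can also be chosen so that all its non-trivial elements are regular semisimple.
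\end{thrm}
\begin{proof}
Put $\kappa:=\max(|\Gamma|,\aleph_0)$, and make the choice (a) or (b) of Section \ref{sec:generic} that corresponds to the assumption.
Then $\Gamma$ is admissible.

Let $\Gamma\leq\bG(k)$.
Choose $a_1,a_2,\dots\in G$ so that each $a_i$ is generic over the algebraic closure of $k(a_1,\dots,a_{i-1})$.
If $\Omega=\mathbb C$ and $\kappa=\aleph_0$, then generic points have full measure at each step, and we take $a_i$ in the $i$th member of a countable base of non-empty open subsets of $G$.
By Proposition \ref{prop:free}, $\Delta_0:=\langle\Gamma,a_1,a_2,\dots\rangle$ is admissible and is the free product of $\Gamma$ with a free group.
Thus $\Gamma\leq\Delta_0$ adds no torsion.

Suppose that all the $a_i$ lie in a proper closed subvariety of $\bG$.
This subvariety is defined over an extension of $k$ of some finite transcendence degree $e$.
Computing the transcendence degree of $(a_1,\dots,a_N)$ over that extension gives $N\dim\bG-e\leq N(\dim\bG-1)$ for all $N$, which is impossible.
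So $\Delta_0$ has the density properties in (3).

Given $\Delta_\nu$, list its pairs $(g,h)$ with $g\neq1$ in a sequence of length $\kappa$.
Apply Proposition \ref{prop:step} to them successively, each time to the group obtained so far, and take unions at limit ordinals.
All the groups in this chain have cardinality $\kappa$ and are admissible.
Let $\Delta_{\nu+1}$ be their union, and put $\Delta:=\bigcup_{\nu<\omega}\Delta_\nu$.

The group $\Delta$ is admissible and $\Gamma\leq\Delta$ adds no torsion.
Any $g\neq1$ and $h$ in $\Delta$ lie in some $\Delta_\nu$, so $h$ is a product of $\Delta_{\nu+1}$-conjugates of $g^{\pm1}$, with the stated number of factors in the algebraic case.
This proves (1) and (4).
\end{proof}

\begin{thrm}\label{thm:linear}
Let $F$ be any field and let $\Gamma\leq\GL_n(F)$.
There are an extension $\Omega$ of $F$ and an infinite simple group $\Delta\leq\PGL_{n+1}(\Omega)$ that contains $\Gamma$, such that every finite subgroup of $\Delta$ is conjugate in $\Delta$ to a subgroup of $\Gamma$.
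In particular, every torsion-free linear group embeds in a torsion-free simple linear group over a field of the same characteristic.
\end{thrm}
\begin{proof}
Take $\Omega\supseteq F$ algebraically closed and uncountable, with $|\Omega|>|\Gamma|$.
The map $\gamma\mapsto\operatorname{diag}(\gamma,1)$ embeds $\Gamma$ in $\PGL_{n+1}(\Omega)$, and Theorem \ref{thm:main} applies.
The group $\PGL_{n+1}(\Omega)$ is linear, since it acts faithfully on matrices by conjugation.
\end{proof}

\subsubsection*{Examples}
If $\Gamma$ is finite, we obtain an infinite simple linear group whose maximal finite subgroups are exactly the conjugates of $\Gamma$.

Next, let $\pi$ be a set of primes.
Let $\Gamma\leq\SO(3)$ consist of the rotations about a fixed axis whose orders are finite and have all their prime factors in $\pi$.
Since $\SO(3)$ is a real form of $\PGL_2(\mathbb C)$, Theorem \ref{thm:main} gives a countable dense simple subgroup of $\SO(3)$ which has an element of prime order $p$ if and only if $p\in\pi$.
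Letting $\pi$ range over the sets of odd primes, we get $2^{\aleph_0}$ pairwise non-isomorphic countable simple subgroups of $\SO(3)$ without involutions.

\subsection{Torsion-free simple groups}
A group is \emph{locally indicable} if each of its non-trivial finitely generated subgroups maps onto $\mathbb Z$.
Such groups are left orderable \cite{BH}.
The class is closed under free products and unions of chains.
We also use the following theorem of Howie \cite{Howie}: if $A$ and $F$ are locally indicable, and $R\in A*F$ is cyclically reduced of length at least two and is not a proper power, then the quotient of $A*F$ by the normal closure of $R$ is locally indicable.

\begin{thrm}\label{thm:torsionfree}
Every connected simple Lie group with trivial centre has a countable dense subgroup which is simple and torsion-free.
Every adjoint simple algebraic group over $\Omega$ has a countable Zariski dense subgroup which is simple and torsion-free.
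These subgroups can be chosen to be locally indicable, with all their non-trivial elements regular semisimple.
\end{thrm}
\begin{proof}
A connected simple Lie group with trivial centre is either a complex adjoint simple group or the identity component of a real form of one.
So everything except local indicability follows from Theorem \ref{thm:main} with $\Gamma=1$.

In the proof of that theorem $\Delta_0$ is now free, so it suffices to check that Proposition \ref{prop:step} preserves local indicability.
If the group to which it is applied is locally indicable, then so is the free product $A$.
Eliminating $y_1$ and $y_2$ from \eqref{eq:Pi} shows that $\Pi$ is the quotient of $A*\langle e_2,e_3\rangle$ by the single relation \eqref{eq:relation}, that is, by the relator
\begin{displaymath}
u_1\cdot e_2^{-1}\cdot u_2\cdot(e_2e_3^{-1})\cdot u_3^{-1}\cdot e_3.
\end{displaymath}
This word is cyclically reduced of length six.
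It is not a proper power, because its three syllables in the free group $\langle e_2,e_3\rangle$ are distinct.
By Howie's theorem $\Pi$ is locally indicable.
\end{proof}

\end{document}
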